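\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mr}{mr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\val}{val}
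\DeclareMathOperator{\bd}{bd}

\title{Generic projections and the inapproximability of tensor rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the rank of four-way tensors is NP-hard to approximate within any constant factor, under randomized reductions and over any field of characteristic zero. The same holds in every fixed order $d\geq 4$, and for the Waring rank of forms of any fixed degree $d\geq 4$. The best factor previously published was $1+1/1886$. The geometric part of the proof shows that short decompositions of a generic projection of a four-way tensor lift to decompositions of the tensor itself, up to a few variables. This lets tensor rank simulate low-rank matrix completion with a bounded number of missing blocks. We then show that the latter problem is hard, by studying approximate representations of algebras in the rank metric. The case of order three remains open.
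\end{abstract}

{\footnotesize
\noindent\textbf{Keywords:} Tensor rank, Waring rank, Hardness of approximation, Terracini's lemma, Matrix completion, Quantum expanders.

\noindent\textbf{AMS Mathematical Subject Classification 2020:} Primary 68Q17; Secondary 14N07, 15A69, 15A83.
}

\tableofcontents

\section{Introduction}

The rank of a tensor is the least number of decomposable tensors adding up to it. It measures the cost of evaluating multilinear maps \cite{BCS97}, and its geometry is that of secant varieties of Segre products. H{\aa}stad \cite{Has90} proved that computing the rank is NP-hard over $\QQ$ and over finite fields; see \cite{HL13} for the real and complex cases. Shitov \cite{Shi16} and Schaefer and \v{S}tefankovi\v{c} \cite{SS18} showed that the problem is equivalent to solving polynomial equations over the ground field.

Much less is known about \emph{approximating} the rank. Song, Woodruff and Zhong \cite{SWZ19} excluded some factor larger than one, assuming the exponential time hypothesis. NP-hardness for such a factor is due to Bl\"aser, Ikenmeyer, Jindal and Lysikov \cite{BIJL18} and to Swernofsky \cite{Swe18}, who reached every factor below $1+1/1886$. These results concern order three, hence hold in every higher order, and we know of no better published factor in any fixed order. They leave open whether, for tensors of a fixed order, the rank can be computed in polynomial time up to a constant factor.

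The difficulty is tied to the shortage of lower bounds. A reduction with a large gap has to output tensors whose rank is far above all efficiently computable lower bounds, such as ranks of flattenings. For explicit tensors very little of this kind is available; see \cite{AFT11,Lov26}. Counting parameters gives strong bounds for generic tensors, but it does not distinguish satisfiable formulas from unsatisfiable ones. We use generic parameters only to control the \emph{shape} of all short decompositions. The size of a decomposition is then bounded by decoding a solution from it.

\medskip
\noindent\textbf{Main results.}\\
For a tensor $T$ with entries in a field $\KK$, we write $\rk_{\KK}(T)$ for its rank over $\KK$. Tensors are given by the list of all their entries. Our main theorem answers the question above in every order $d\geq 4$.

\begin{theo*}[Theorem \ref{thm:main}]
Fix integers $d\geq 4$ and $M\geq 1$. There is a randomized polynomial-time algorithm that turns a Boolean formula into an integer tensor $T$ of order $d$ and an integer $k$ such that:
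\begin{enumerate}
\item[(i)] if the formula is satisfiable, then $\rk_{\QQ}(T)\leq k$;
\item[(ii)] otherwise, $\rk_{\CC}(T)>Mk$ with probability at least $1/2$.
\end{enumerate}
\end{theo*}

Consequently, unless $\mathrm{NP}=\mathrm{ZPP}$, neither the rank of four-way tensors nor the Waring rank of quartics has a polynomial-time constant-factor approximation, over any field of characteristic zero (Corollary \ref{cor:main}).

The proof has two halves. The first one concerns block matrices in which some blocks are missing. We write $\mr(Q)$ for the least rank of a complex completion of such a partial matrix $Q$.

\begin{theo*}[Theorem \ref{thm:transfer}]
Fix a pattern of missing blocks. Given partial matrices $Q_1,\ldots,Q_q$ with $n\times n$ blocks, where $q$ is a suitable polynomial in $n$, there is a four-way tensor $T$ of polynomial size, depending on auxiliary parameters, with the following properties. For rational data and any rational completions $\widehat Q_p$ one has $\rk_{\QQ}(T)\leq\sum_p\rk\widehat Q_p+2q$. For generic parameters one has
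\[
\rk_{\CC}(T)\geq \mr(Q_1\oplus\cdots\oplus Q_q)-3q.
\]
\end{theo*}

The tensor is built by nested projections, each round of which makes one missing block cheap to fill. For the lower bound we undo the projections one at a time (Proposition \ref{prop:lift}). This rests on differentiating a decomposition, as in Terracini's lemma, and on a bound for the linear relations among the four parts of the resulting tangent space (Lemma \ref{lem:relations}).

The second half shows that this completion problem is hard within any constant (Proposition \ref{prop:amplify}). Hardness of matrix completion has been studied since the work of Peeters \cite{Pee96}; see also \cite{HMRW14}. Here we need a version in which the number of missing blocks does not grow with the input, and in which the lower bound survives direct sums. We obtain it by placing an instance of Label Cover, together with a family of quantum expanders, inside the known blocks.

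\medskip
\noindent\textbf{Organisation of this paper.}\\
In \S\ref{sec:prelim}, we fix notation and state the results we import. In \S\ref{sec:lift}, we prove the lifting result, and in \S\ref{sec:transfer} we apply it to partial matrices. In \S\ref{sec:models}, we decode labelings from approximate representations. In \S\ref{sec:hardness}, we amplify the gap and prove Theorem \ref{thm:main}. In \S\ref{sec:outlook}, we explain why order three is not covered and list some questions.

\section{Ranks, partial matrices and Label Cover}\label{sec:prelim}

Vector spaces are complex and finite-dimensional, and $\rk=\rk_\CC$. The Hilbert--Schmidt norm is denoted $\|\cdot\|$.

\begin{definition}[{\bf Partial matrices}]
A \emph{pattern} consists of finite sets $I,J$ and a subset $\cK\subset I\times J$. A \emph{partial matrix} $Q$ with this pattern is a collection of $n\times n$ matrices $Q_{ij}$, for $(i,j)\in\cK$. These are the \emph{known} blocks, and the others are \emph{missing}. A \emph{completion} is an $I\times J$ block matrix with the prescribed known blocks, and $\mr(Q)$ is the least rank of a complex completion.

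The \emph{direct sum} $Q_1\oplus\cdots\oplus Q_q$ has the same pattern, with known blocks $\bigoplus_p(Q_p)_{ij}$. In a completion, its missing blocks are arbitrary $nq\times nq$ matrices.
\end{definition}

\begin{definition}[{\bf Label Cover}]
A \emph{$(\Sigma,\Delta)$-instance} $\cG$ is a directed graph on a vertex set $U$, in which every vertex lies on exactly $\Delta$ edges, together with a map $\pi_{uv}\colon\Sigma\to\Sigma$ for every edge $(u,v)$. A labeling $f\colon U\to\Sigma$ \emph{satisfies} the edge $(u,v)$ if $f(v)=\pi_{uv}(f(u))$. The largest fraction of edges satisfied by a labeling is denoted $\val(\cG)$.
\end{definition}

\begin{theorem}[\cite{ALMSS98,Raz98,Fei98}]\label{thm:LC}
For every $\varepsilon>0$ there are a finite set $\Sigma$ and an integer $\Delta$ such that it is NP-hard to distinguish $(\Sigma,\Delta)$-instances with $\val(\cG)=1$ from those with $\val(\cG)<\varepsilon$.
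\end{theorem}

The usual statement has a bipartite graph with constant degrees $\Delta_1,\Delta_2$ on its two sides. To get the version above, replace each vertex on side $i$ by $\Delta_i$ copies and each edge by a complete bipartite graph. This does not change the value.

\begin{definition}[{\bf Separated families}]
A family $(X_{u,1},\ldots,X_{u,s})_{u\in U}$ of $s$-tuples of unitary $\mu\times\mu$ matrices is \emph{$\eta$-separated} if the operator
\[
Y\longmapsto \frac1s\sum_{k=1}^sX_{u,k}\,Y X_{v,k}^*
\]
has norm less than $1-\eta$ on the space of all matrices when $u\neq v$, and on the space of traceless matrices when $u=v$.
\end{definition}

\begin{theorem}[{\bf Pisier} \cite{Pis14}]\label{thm:pisier}
There are an integer $s$ and constants $\eta,c>0$ such that, for all large $\mu$, there is an $\eta$-separated family of at least $e^{c\mu^2}$ $s$-tuples of unitary $\mu\times\mu$ matrices.
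\end{theorem}

We fix these $s$ and $\eta$ throughout, and simply say \emph{separated}.

\section{Lifting decompositions along generic projections}\label{sec:lift}

\subsection{Relations among tangent spaces}

Consider $R$ quadruples of vectors $(v_{\rho,0},\ldots,v_{\rho,3})\in V_0\times\cdots\times V_3$, some of which may be zero. For $X\subset\{0,1,2,3\}$, let $E_X$ be the span of the $R$ tensors $\bigotimes_{i\in X}v_{\rho,i}$. The \emph{$V_i$-part} is
\[
P_i=V_i\otimes E_{\{0,1,2,3\}\setminus\{i\}}\subset V_0\otimes V_1\otimes V_2\otimes V_3 .
\]
For nonzero vectors, the sum of the four parts is the span of the tangent spaces to the Segre cone at the given points. We show that this sum is nearly direct once a few variables are discarded. It is essential that nothing is discarded from $V_0$.

\begin{lemma}\label{lem:relations}
For every $\lambda>0$ there are subspaces $K_i\subset V_i$, for $i=1,2,3$, of total dimension at most $3R/\lambda$, with the following property. After replacing each $V_i$ by $V_i/K_i$ and the vectors by their images, the kernel of the sum map $P_0\oplus\cdots\oplus P_3\to V_0\otimes\cdots\otimes V_3$ has dimension at most $36\lambda R$.
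\end{lemma}

The proof uses a Kempf--Ness minimization \cite{KN79} followed by a trace estimate. Scaling and trace estimates are combined in a similar way in \cite{BDWY11} and \cite{Lov26}. The passage from weights to subspaces is like the comparison of $G$-stable rank and slice rank in \cite{Der22}.

\begin{proof}
In this proof, sums over $i<j$ run over the three pairs in $\{1,2,3\}$. We want to have
\begin{equation}\label{eq:nodrop}
\sum_{i<j}\dim\big(E_{ij}\cap(K_i\otimes V_j+V_i\otimes K_j)\big)\leq\lambda\sum_{i=1}^3\dim K_i\quad\text{for all subspaces }K_i\subset V_i .
\end{equation}
If some triple of subspaces violates this, pass to the quotients by it. Then $\sum_{i<j}\dim E_{ij}$, which is initially at most $3R$, drops by the left-hand side of \eqref{eq:nodrop}. So \eqref{eq:nodrop} holds after discarding at most $3R/\lambda$ dimensions in total.

Fix Hermitian products, and let $\omega_{ij}$ be a Pl\"ucker vector of $E_{ij}$. For invertible contractions $g_i$ of $V_i$, where $i=1,2,3$, put
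\[
\Phi(g)=\sum_{i<j}\log\|(g_i\otimes g_j)\omega_{ij}\|-3\lambda\sum_{i=1}^3\log|\det g_i| .
\]
We claim that $\Phi$ attains its minimum. Up to a unitary factor on the left, $g_i$ is diagonal in some orthonormal basis, with entries $e^{-x_{ik}}$ and $x_{ik}\geq0$. Let $|x|=\sum_{i,k}x_{ik}$. Give the basis tensors of $V_i\otimes V_j$ the weights $x_{ik}+x_{jk'}$, and let $F_\tau$ be the span of those of weight greater than $\tau$. By the greedy algorithm for matroids, the least total weight of a nonzero Pl\"ucker coordinate of $E_{ij}$ is
\[
w_{ij}=\int_0^\infty\dim(E_{ij}\cap F_\tau)\,d\tau .
\]
We have $F_\tau\subset K_i\otimes V_j+V_i\otimes K_j$, where $K_i$ is spanned by the basis vectors with $x_{ik}>\tau/2$. Integrating \eqref{eq:nodrop} gives $\sum_{i<j}w_{ij}\leq2\lambda|x|$. The Pl\"ucker coordinates that are nonzero for one triple of orthonormal bases are bounded away from zero for nearby triples, and the set of triples is compact. Hence $\Phi(g)\geq\lambda|x|-O(1)$, which proves the claim.

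Changing the Hermitian products, we may assume that the minimum is attained at the identity. Let $\Pi_{ij}$ be the orthogonal projector onto $E_{ij}$. For a unit vector $\xi\in V_j$, the derivative of $\Phi$ along $g_j=1-\tau\xi\xi^*$ at $\tau=0^+$ is nonnegative. This says that $\sum_{i\neq j}\tr\big(\Pi_{ij}(1\otimes\xi\xi^*)\big)\leq3\lambda$. Therefore the partial traces satisfy
\begin{equation}\label{eq:marginal}
\tr_{V_i}\Pi_{ij}\leq3\lambda\cdot 1_{V_j}\qquad\text{for distinct }i,j\in\{1,2,3\}.
\end{equation}

Let $\Pi_i$ be the orthogonal projector onto $P_i$. Take distinct $h,i\in\{0,1,2,3\}$ with $i\neq0$, and choose $j\in\{1,2,3\}\setminus\{h,i\}$. Then $\Pi_h\leq\Pi_{ij}\otimes1$. Moreover $\Pi_i=1_{V_i}\otimes\Pi'$, where $\Pi'$ is a projector of rank at most $R$. By \eqref{eq:marginal},
\[
\tr(\Pi_h\Pi_i)\leq\tr\big((\tr_{V_i}\Pi_{ij}\otimes1)\,\Pi'\big)\leq3\lambda R .
\]
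The Gram operator of the sum map is $1+O$, where $O$ is Hermitian and $\|O\|^2=\sum_{h\neq i}\tr(\Pi_h\Pi_i)\leq36\lambda R$. The kernel of the sum map is the $(-1)$-eigenspace of $O$, so its dimension is at most $\|O\|^2$.
\end{proof}

\subsection{The lifting result}

Fix a pattern $(I,J,\cK)$. We consider tensors $T\in A\otimes B\otimes C\otimes D$, where $A=\bigoplus_{i\in I}A_i$ and $B=\bigoplus_{j\in J}B_j$. The spaces $A_i$, $B_j$, $C$ and $D$ are the \emph{legs}. The block $(i,j)$ has the four legs $A_i,B_j,C,D$, and $T_{ij}$ is the corresponding component of $T$.

\begin{definition}[{\bf Decompositions with defects}]
A \emph{$\cK$-decomposition of $T$ of length $r$ with defects $(e_W)$} consists, for every leg $W$, of a surjection $\pi_W\colon W\to\overline W$ with $\dim\ker\pi_W\leq e_W$ and of vectors $v^W_1,\ldots,v^W_r\in\overline W$, such that
\[
(\pi_{A_i}\otimes\pi_{B_j}\otimes\pi_C\otimes\pi_D)\,T_{ij}=\sum_{\rho=1}^rv_\rho^{A_i}\otimes v_\rho^{B_j}\otimes v_\rho^C\otimes v_\rho^D\qquad\text{for all }(i,j)\in\cK .
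\]
\end{definition}

\begin{proposition}\label{prop:lift}
Let $V=\bigoplus_\gamma V_\gamma$ be a leg of $T$, with $\dim V_\gamma\leq v$ for all $\gamma$. Let $\varphi=\bigoplus_\gamma\varphi_\gamma\colon V\to V'=\bigoplus_\gamma\CC^h$, where the entries of the matrices $\varphi_\gamma$ are algebraically independent over the field generated by the entries of $T$. Suppose that $\varphi T$ has a $\cK$-decomposition of length $r$ with defects $(e_W)$, where $e_V$ denotes the defect on $V'$.

Let $R\geq\max\{r,\rk T\}$ and $\lambda>0$. Let $\cP$ be a set of legs containing at most one leg of each block in $\cK$, and put
\[
f_W=e_W\ \text{ for }W\in\cP,\qquad f_W=e_W+6R|\cK|/\lambda\ \text{ for }W\notin\cP .
\]
Then $T$ has a $\cK$-decomposition of length $r$ with defect $f_W$ on each leg $W\neq V$, and with defect
\[
e_V+\frac2h\big(72\lambda R|\cK|+vf_V\big)
\]
on $V$.
\end{proposition}

\begin{proof}
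Let $\cK_V\subset\cK$ be the set of known blocks having $V$ as a leg. Let $X$ be the direct sum, over these blocks, of the tensor products of their other three legs. Define $\overline X$ likewise, and let $\pi\colon X\to\overline X$ be the induced map. The components of $T$ in $\cK_V$ form an element $t\in V\otimes X$. Put $\overline t=(1\otimes\pi)t$, which we also view as a map $V^*\to\overline X$. On $\cK_V$, the given decomposition reads
\begin{equation}\label{eq:dec}
(\pi_{V'}\varphi\otimes\pi)\,t=\sum_{\rho=1}^rv_\rho\otimes x_\rho ,
\end{equation}
where each component of $x_\rho\in\overline X$ is a product of three vectors $v_\rho^W$. Let $E=\langle x_1,\ldots,x_r\rangle$. Our goal is to show that $\overline t$ has small rank modulo $E$. Put $E^+=E+\overline t(\im\varphi^{\mathsf T})$. By \eqref{eq:dec}, $\dim E^+/E\leq e_V$.

\smallskip
\emph{Differentiating.} Choose bases of all the quotient spaces. Fix an entry of some $\varphi_\gamma$, and let $\psi\colon V\to V'$ be the corresponding matrix unit. By algebraic independence, there is a derivation $\partial$ of the field $\CC$ with $\partial T=0$ and $\partial\varphi=\psi$. Applying it entrywise to \eqref{eq:dec} gives
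\[
(\pi_{V'}\psi\otimes1)\,\overline t=y+z,
\]
where
\[
y=\sum_\rho\partial v_\rho\otimes x_\rho-\big((\partial\pi_{V'})\varphi\otimes1\big)\overline t,\qquad
z=\sum_\rho v_\rho\otimes\partial x_\rho-(\pi_{V'}\varphi\otimes\partial\pi)\,t .
\]
Note that $y\in\overline{V'}\otimes E^+$.

Fix a block in $\cK_V$. Consider at most $2R$ quadruples of vectors in its four quotient legs: those of the given decomposition, and the images of those of a fixed rank decomposition of $T$. By the Leibniz rule, the component of $z$ in this block lies in the sum of the three parts other than the $\overline{V'}$-part. It also lies in the $\overline{V'}$-part, because $z\in\overline{V'}\otimes(E+\im\overline t)$.

Apply Lemma \ref{lem:relations} to these quadruples, taking for $V_0$ the leg in $\cP$ if there is one. In the resulting quotient, the component of $z$ lies in a space of dimension at most $72\lambda R$ that does not depend on $\psi$. This remains true in any further quotient.

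Do this for every block in $\cK_V$, and divide each leg by all the subspaces obtained for it. We keep the notation for the images. The defects are now $f_W$, and we still have $\dim E^+/E\leq e_V$. Moreover,
\begin{equation}\label{eq:span}
\text{the tensors }(\pi_{V'}\psi\otimes1)\,\overline t\text{ span at most }72\lambda R|\cK|\text{ dimensions in }\overline{V'}\otimes(\overline X/E^+).
\end{equation}

\smallskip
\emph{Counting.} Let $r_\gamma\leq v$ be the dimension of the image of $\overline t(V_\gamma^*)$ in $\overline X/E^+$. Choose standard basis vectors of $V'$ whose images form a basis of $\overline{V'}$, and suppose that $h_\gamma$ of them lie in the summand $\gamma$. The tensors in \eqref{eq:span} span the products of $\pi_{V'}(\CC^h)$ and $\overline t(V_\gamma^*)$, summand by summand. Hence $\sum_\gamma h_\gamma r_\gamma\leq72\lambda R|\cK|$. Since $\sum_\gamma(h-h_\gamma)\leq f_V$, at most $2f_V/h$ indices have $h_\gamma<h/2$. Therefore
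\[
\sum_\gamma r_\gamma\leq\frac2h\big(72\lambda R|\cK|+vf_V\big).
\]
The subspace $\overline t^{\,-1}(E)\subset V^*$ has codimension at most $e_V+\sum_\gamma r_\gamma$. Let $\pi_V\colon V\to\overline V$ be the quotient dual to it. Then $(\pi_V\otimes1)\overline t=\sum_\rho\widetilde v_\rho\otimes x_\rho$ for some $\widetilde v_\rho\in\overline V$. Replacing $v_\rho$ by $\widetilde v_\rho$ gives the required decomposition, since the blocks outside $\cK_V$ do not involve these vectors.
\end{proof}

\section{From partial matrices to four-way tensors}\label{sec:transfer}

Fix a pattern with missing blocks $(i_1,j_1),\ldots,(i_m,j_m)$, and a block size $n$. Put
\[
L=100\,n|I||J|,\qquad\kappa_l=L^{50^l},\qquad q_l=\kappa_m/\kappa_l\quad(0\leq l\leq m),\qquad q=q_0 .
\]
Split $\{1,\ldots,q\}$ into $q_l$ consecutive intervals of equal length, called the \emph{$l$-clusters}. Each $l$-cluster is a union of $(l-1)$-clusters.

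Let $Q_1,\ldots,Q_q$ be partial matrices, with the missing blocks filled by zeros. Let all $A_i$ and $B_j$ be copies of $\bigoplus_{p=1}^q\CC^n$, and regard $Q_p$ as an element of $A\otimes B$ supported on the $p$-th summands. Let $C=D=\CC^q$, with bases $c_p$ and $d_p$, and put
\[
T_0=\sum_{p=1}^qQ_p\otimes c_p\otimes d_p .
\]
We define $T_l$ from $T_{l-1}$ as follows, writing $\kappa=\kappa_{l-1}$. Each leg of $T_{l-1}$ is a direct sum indexed by the $l$-clusters. For each $l$-cluster we apply three linear maps, to the corresponding summands of $A_{i_l}$, $B_{j_l}$ and $C$. Their targets have dimensions
\[
\kappa^9,\qquad\kappa^9,\qquad\kappa^{31},
\]
respectively. Before and after this operation, each summand of each leg has dimension at most $\kappa_l=\kappa^{50}$.

Let $\varphi$ be the list of the entries of all these maps, and put $T(Q_1,\ldots,Q_q;\varphi)=T_m$. For a fixed pattern, this tensor has size polynomial in $n$ and is computable in polynomial time. Its entries are integer polynomials of bounded degree in $\varphi$ and in the entries of the $Q_p$.

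\begin{theorem}\label{thm:transfer}
Let $T=T(Q_1,\ldots,Q_q;\varphi)$.
\begin{enumerate}
\item[(i)] If $\varphi$ is rational and $\widehat Q_p$ is a rational completion of $Q_p$ for each $p$, then $\rk_\QQ(T)\leq\sum_p\rk\widehat Q_p+2q$.
\item[(ii)] If the entries of $\varphi$ are algebraically independent over the field generated by the entries of the $Q_p$, then $\rk_\CC(T)\geq\mr(Q_1\oplus\cdots\oplus Q_q)-3q$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Write $T_0=\sum_p\widehat Q_p\otimes c_p\otimes d_p-\sum_{l=1}^mY_l$, where $Y_l$ is the component of the first sum in the block $(i_l,j_l)$. After the first $l$ rounds of maps, $Y_l$ becomes a direct sum of $q_l$ tensors whose first three factors have dimensions $\kappa_{l-1}^9,\kappa_{l-1}^9,\kappa_{l-1}^{31}$. Its rank is then at most $q_l\kappa_{l-1}^{49}=q_{l-1}$. Linear maps do not increase rank, and $\sum_lq_{l-1}\leq2q$.

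(ii) Let $r=\rk T$ and $R=Lq$. All the tensors below are images of $T_0$, so they have rank at most $R$. Let $\cK_l$ be the set of all blocks except $(i_{l+1},j_{l+1}),\ldots,(i_m,j_m)$. We prove by descending induction on $l$ that
\begin{equation}\label{eq:induction}
T_l\text{ has a $\cK_l$-decomposition of length $r$ with all defects at most }q_l/\kappa_l .
\end{equation}
This is clear for $l=m$. Assume it for some $l\geq1$, and write $\kappa=\kappa_{l-1}$ and $q'=q_{l-1}$. Then $R=\kappa q'$, and the defects are at most $e=q'\kappa^{-99}$. Since $72|I||J|\leq\kappa$, we have
\[
6R|\cK_{l-1}|/\lambda\leq\kappa^2q'/\lambda,\qquad72\lambda R|\cK_{l-1}|\leq\lambda\kappa^2q' .
\]
We forget the block $(i_l,j_l)$ and apply Proposition \ref{prop:lift} three times. Each time the set of known blocks is $\cK_{l-1}$, $v=\kappa^{50}$ and $\cP=\{A_{i_l},B_{j_l}\}$.

First take $V=C$, $h=\kappa^{31}$ and $\lambda=\kappa^{25}$. The defect on $C$ becomes at most
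\[
e+2\kappa^{-31}\big(\kappa^{27}q'+\kappa^{50}(e+q'\kappa^{-23})\big)\leq7q'\kappa^{-4}.
\]
The other defects outside $\cP$ grow by at most $q'\kappa^{-23}$, and those in $\cP$ do not change.

Next take $V=A_{i_l}$, and then $V=B_{j_l}$, both with $h=\kappa^9$ and $\lambda=\kappa^5$. In each case the defect on $V$ is still at most $e$ beforehand, and it becomes at most
\[
e+2\kappa^{-9}\big(\kappa^7q'+\kappa^{50}e\big)\leq3q'\kappa^{-2}.
\]
Each time, the defects outside $\cP$ grow by at most $q'\kappa^{-3}$. As $\kappa\geq100$, all defects are now at most $q'/\kappa$. This proves \eqref{eq:induction} for $l-1$.

Thus $T_0$ has a $\cK$-decomposition of length $r$ with defects at most $q/L$. A subspace of codimension $e$ in $\CC^q$ contains a vector with at most $e$ zero coordinates. So we may contract the last two factors with elements of $\overline C^*$ and $\overline D^*$ in such a way that $T_0$ becomes $Q'=\bigoplus_p\chi_pQ_p$, where $\chi_p=0$ for at most $2q/L$ indices.

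Choose sections of the maps $\pi_{A_i}$ and $\pi_{B_j}$. Composing each map with its section gives block diagonal operators on $A$ and $B$. Applying them changes $Q'$ by a matrix of rank at most $(|I|+|J|)q/L\leq q$, and the result agrees on the known blocks with a matrix of rank at most $r$. Hence $\mr(Q')\leq r+q$. Finally, rescale the rows belonging to each $p$ with $\chi_p\neq0$, and add the remaining matrices $Q_p$, each of rank at most $L$. This gives $\mr(\bigoplus_pQ_p)\leq r+3q$.
\end{proof}

\section{Approximate representations and labelings}\label{sec:models}

\subsection{The algebra of Label Cover}

Fix $\Sigma$ and $\Delta$. Let $\cF$ be the free associative ring on generators $x_1,\ldots,x_s$ and $y_\pi$, where $\pi$ runs over all maps $\Sigma\to\Sigma$. Let $\cA$ be obtained from $\cF$ by adjoining orthogonal idempotents $\epsilon_\sigma$, for $\sigma\in\Sigma$, with sum $1$ and subject to
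\begin{equation}\label{eq:algebra}
x_k\epsilon_\sigma=\epsilon_\sigma x_k\epsilon_\sigma,\qquad y_\pi\epsilon_\sigma=\epsilon_{\pi(\sigma)}y_\pi\epsilon_\sigma .
\end{equation}
The map $\cF\to\cA$ is injective. Indeed, $\cA$ acts on $\bigoplus_{\sigma\in\Sigma}\cF$: each $\epsilon_\sigma$ is a coordinate projection, each generator of $\cF$ multiplies on the left, and $y_\pi$ also moves the summand $\sigma$ to the summand $\pi(\sigma)$. Adding up the coordinates recovers the left regular representation of $\cF$.

Let $\cG$ be a $(\Sigma,\Delta)$-instance with vertex set $U$, and let $(X_{u,1},\ldots,X_{u,s})_{u\in U}$ be tuples of $\mu\times\mu$ matrices. These data define an action of $\cF$ on
\[
H=\bigoplus_{u\in U}\CC^\mu .
\]
The generator $x_k$ acts by $\bigoplus_uX_{u,k}$. The generator $y_\pi$ acts by the block matrix whose $(v,u)$ block is the identity if there is an edge $(u,v)$ with $\pi_{uv}=\pi$, and zero otherwise. A labeling that satisfies all edges extends this action to $\cA$: let $\epsilon_\sigma$ project onto the summands with label $\sigma$. The goal of this section is a robust converse.

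\subsection{Almost invariant subspaces}

For $F\subset U$, let $H_F\subset H$ be the sum of the summands indexed by $F$. For a subspace $V\subset H$, put $\bd(V)=\sum_k\dim\big((V+x_kV)/V\big)$. The next lemma starts with the argument of Lubotzky and Zelmanov \cite{LZ08}, and uses convexity to pass from the Hilbert--Schmidt norm to dimensions.

\begin{lemma}\label{lem:rigid}
If the family of tuples is separated, then for every subspace $V\subset H$ there is $F\subset U$ such that
\[
\dim(V+H_F)-\dim(V\cap H_F)\leq16\,\eta^{-2}\bd(V).
\]
\end{lemma}

\begin{proof}
Let $\Pi$ and $\Pi_u$ be the orthogonal projectors onto $V$ and onto the summand $u$, and let $z_u(V)=\tr(\Pi_u\Pi)\in[0,\mu]$. Put $\Psi(Y)=\frac1s\sum_kx_kYx_k^*$ and $Y_0=\Pi-\sum_u(z_u/\mu)\Pi_u$. By separation, $\eta\|Y_0\|\leq\|\Psi(Y_0)-Y_0\|=\|\Psi(\Pi)-\Pi\|$. We also have
\[
\|x_k\Pi x_k^*-\Pi\|^2\leq2\dim\big((V+x_kV)/V\big),\qquad\|Y_0\|^2=\sum_uz_u(1-z_u/\mu).
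\]
Writing $\langle z\rangle=\min\{z,\mu-z\}\leq 2z(1-z/\mu)$, we obtain
\begin{equation}\label{eq:vertex}
\sum_u\langle z_u\rangle\leq4\eta^{-2}\bd(V).
\end{equation}

The torus $(\CC^*)^U$ commutes with the $x_k$. So $\bd(V')\leq\bd(V)$ for every $V'$ in the closure of the torus orbit of $V$ in the Grassmannian. The map $z$ is the moment map of this action, and the image of an orbit closure under it is convex \cite[Theorem 2]{Ati82}. Thus \eqref{eq:vertex} holds at every point of this convex set.

Let $z=z(V)$ and $F=\{u\mid z_u\geq\mu/2\}$. The orbit closure contains the direct sum of $V\cap H_F$ and the projection of $V$ to $H_{U\setminus F}$. Let $z'$ be the moment vector of this subspace. The quantity to be bounded equals $\sum_u|z'_u-\mu\mathbf 1_F(u)|$. For each $u$,
\[
|z_u'-\mu\mathbf 1_F(u)|\leq\langle z_u\rangle+\langle z'_u\rangle+2\big\langle(z_u+z'_u)/2\big\rangle .
\]
Indeed, if $z_u$ and $z_u'$ lie on the same side of $\mu/2$, then the left-hand side is $\langle z'_u\rangle$. Otherwise the right-hand side is at least $\mu$. Now apply \eqref{eq:vertex} to $z$, to $z'$ and to their midpoint.
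\end{proof}

\subsection{Decoding}

Fix $M\geq1$. Below, $a$ denotes a column and $b$ a row of three elements of $\cA$, so that $ba\in\cA$.

\begin{definition}[{\bf Models}]
Consider an instance $\cG$ together with a separated family indexed by its vertices, and let $N=\dim H$. Let $\cB\subset\cA$ be finite and let $\delta>0$. A \emph{$(\cB,\delta)$-model} consists of a number $\rho\leq MN$, a vector space $S$ with $\dim S\leq(3+\delta)\rho$, and, for all $a,b\in\cB^3$, subspaces $W(a),K(b)\subset S$ and linear maps
\[
\alpha_a\colon H\to W(a),\qquad\beta_b\colon S\to H\ \text{ with }\ K(b)\subset\ker\beta_b ,
\]
such that:
\begin{enumerate}
\item[(M1)] if $ba=0$, then $W(a)\subset K(b)$;
\item[(M2)] if $ba=1$, then the image of $W(a)$ in $S/K(b)$ has dimension at least $\rho$;
\item[(M3)] if $ba\in\cF$, then $\beta_b\alpha_a$ is the operator by which $ba$ acts on $H$.
\end{enumerate}
\end{definition}

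\begin{proposition}\label{prop:decode}
There are a finite set $\cB\subset\cA$ containing $0$ and $1$, and a number $\delta>0$, depending only on $M,\Sigma,\Delta$, with the following property. If $\val(\cG)<1/(128M^2)$, then there is no $(\cB,\delta)$-model, for any separated family.
\end{proposition}

\begin{proof}
Suppose not. As $\cA$ is countable, there is a sequence of instances of value less than $1/(128M^2)$ with $(\cB_\nu,\delta_\nu)$-models, where the sets $\cB_\nu$ increase to $\cA$ and $\delta_\nu\to0$. We suppress the index $\nu$.

We work with sequences of vector spaces, defined for large $\nu$, and we identify two sequences of linear maps whose difference has rank $o(N)$. The resulting category is the Serre quotient by the sequences of dimension $o(N)$, so it is abelian. Kernels, images, sums and intersections may be computed termwise on representatives. Equalities and inclusions below are meant in this category. Every fixed $a$ or $b$ has entries in $\cB_\nu$ for large $\nu$.

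\smallskip
\emph{Step 1: a representation of $\cA$.} This is von Staudt's coordinatization; see \cite{KY22} for related constructions in the rank metric. Let $a_1,a_2,a_3$ be the columns of an invertible matrix over $\cA$, and let $b_1,b_2,b_3$ be the rows of its inverse. By (M1) and (M2), the map $S\to\bigoplus_iS/K(b_i)$ sends $W(a_i)$ to a subspace of the $i$-th summand of dimension at least $\rho$. Since $\dim S\leq3\rho+o(N)$, this map is injective, and
\begin{equation}\label{eq:frame}
S=W(a_1)\oplus W(a_2)\oplus W(a_3),\qquad K(b_3)=W(a_1)\oplus W(a_2).
\end{equation}
By (M1) again,
\begin{equation}\label{eq:line}
W(a)\subset W(a_1)\oplus W(a_2)\qquad\text{for all }a\in a_1\cA+a_2\cA .
\end{equation}

Let $e_1,e_2,e_3$ be the standard columns and $W_i=W(e_i)$. For $i\neq j$ and $x\in\cA$, \eqref{eq:frame} and \eqref{eq:line} show that $W(e_i+e_jx)$ is a complement of $W_j$ in $W_i\oplus W_j$. So it is the graph of a map $f_{ji}(x)\colon W_i\to W_j$. We have $f_{ji}(0)=0$. The map $f_{ji}(1)$ is invertible, since its graph is also a complement of $W_i$.

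Similarly, $W(e_1+e_2x+e_3z)$ is a complement of $W_2\oplus W_3$, and it lies in both $W(e_1+e_2x)\oplus W_3$ and $W(e_1+e_3z)\oplus W_2$. Hence it is the graph of $(f_{21}(x),f_{31}(z))$. Apply \eqref{eq:line} to
\[
e_1+e_2x+e_3(w+yx)=(e_1+e_3w)+(e_2+e_3y)x .
\]
This gives
\[
f_{31}(w+yx)=f_{31}(w)+f_{32}(y)f_{21}(x)\qquad\text{for all }w,x,y\in\cA .
\]
Identify the three $W_i$ with a single object $W$, by means of $f_{21}(1)$ and $f_{32}(1)$. Taking $w=0$, and $y=1$ or $x=1$, shows that $f_{21}=f_{31}=f_{32}$. This common map $x\mapsto\widehat x$ is therefore a unital ring homomorphism $\cA\to\mathrm{End}(W)$. Note that $\dim W\leq MN+o(N)$.

\smallskip
\emph{Step 2: there are maps $\alpha\colon H\to W$ and $\beta\colon W\to H$ with $\beta\widehat w\alpha=w$ for all $w\in\cF$.} For $v,w\in\cF$, consider $a=e_1+e_2w$ and $b=(v,-1,0)$. Since $W(a)$ is the graph of $\widehat w$, we have $\alpha_a=(\alpha^w,\widehat w\alpha^w,0)$ for some $\alpha^w\colon H\to W$. By \eqref{eq:frame}, applied to the columns $e_1+e_2v,\ e_3,\ -e_2$, the object $K(b)$ is the kernel of the surjection $(\widehat v,-1,0)\colon W^3\to W$. So $\beta_b=\beta^v\circ(\widehat v,-1,0)$ for some $\beta^v\colon W\to H$. Now (M3) reads
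\begin{equation}\label{eq:difference}
\beta^v(\widehat v-\widehat w)\alpha^w=v-w .
\end{equation}

Fix distinct words $w_1,\ldots,w_r$ in the generators of $\cF$, and an integer $k$. Consider the grid of elements $\sum_iz_iw_i$ with $z\in\{1,\ldots,k\}^r$. If $v\neq w$ lie on a line of the grid in direction $i$, then \eqref{eq:difference} gives $\beta^v\widehat w_i\alpha^w=w_i$. So the $k\times k$ block matrix $(\beta^v\widehat w_i\alpha^w-w_i)_{v,w}$, indexed by the points of this line, is block diagonal. It factors through $W\oplus H$. Hence the ranks of its diagonal blocks add up to at most $(M+1)N+o(N)$. Averaging over the grid, we find for each $\nu$ a point $w$ with
\[
\sum_{i=1}^r\rk(\beta^w\widehat w_i\alpha^w-w_i)\leq\frac{r(M+1)N}k+o(N).
\]
Enumerate all words, take $k=r^2$, and let $r$ tend to infinity sufficiently slowly with $\nu$. This yields $\alpha$ and $\beta$.

\smallskip
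\emph{Step 3: $H$ is a quotient of an $\cF$-submodule $Z\subset W$.} Choose representatives for $\alpha$, for $\beta$ and for the images of the generators, and represent each word by the corresponding product. If $\ell$ tends to infinity sufficiently slowly, then
\[
\sum_{|w|\leq\ell+1}\rk(\beta\widehat w\alpha-w)=o(N),
\]
where $w$ runs over words. Put $Z_i=\sum_{|w|\leq i}\im(\widehat w\alpha)$. For some $i\leq\ell$ we have $\dim Z_{i+1}/Z_i\leq(\dim W)/\ell=o(N)$. Then $Z=Z_i$ is an $\cF$-submodule. For a generator $g$ and a word $w$,
\[
(\beta\widehat g-g\beta)\,\widehat w\alpha=(\beta\,\widehat{gw}\,\alpha-gw)-g(\beta\widehat w\alpha-w).
\]
Thus $\beta\colon Z\to H$ is $\cF$-linear. It is surjective because $\beta\alpha=1$.

\smallskip
\emph{Step 4: lists of labels.} For $X\subset\Sigma$, put $W_X=\bigoplus_{\sigma\in X}\widehat\epsilon_\sigma W$. By \eqref{eq:algebra}, the object $\beta(Z\cap W_X)$ is invariant under the $x_k$. By Lemma \ref{lem:rigid}, there are sets $F(X)\subset U$ with
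\[
\beta(Z\cap W_X)=H_{F(X)} .
\]
Let $L_u$ be the set of those $\sigma$ for which $u\in F(X\cup\{\sigma\})\setminus F(X)$ for some $X$.

Call a set of $o(|U|)$ vertices or edges \emph{negligible}. For all $u$ outside a negligible set, the property $u\in F(X)$ is monotone in $X$, fails for $X=\emptyset$ and holds for $X=\Sigma$. For such $u$ it depends only on $X\cap L_u$. In particular $u\in F(L_u)$, and $u\in F(X)$ implies $X\cap L_u\neq\emptyset$.

By \eqref{eq:algebra} we have $y_\pi H_{F(X)}\subset H_{F(\pi(X))}$. So the adjacency matrix of the edges of type $\pi$ from $F(X)$ to $U\setminus F(\pi(X))$ has rank $o(|U|)$. A matrix of rank $r$ with at most $\Delta$ nonzero entries in each row and column has at most $\Delta^2r$ nonzero entries. Hence these edges form a negligible set, for each of the finitely many pairs $(\pi,X)$. Taking $X=L_u$, we conclude that
\begin{equation}\label{eq:lists}
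\pi_{uv}(L_u)\cap L_v\neq\emptyset\qquad\text{for all edges $(u,v)$ outside a negligible set.}
\end{equation}

\smallskip
\emph{Step 5: the lists are short.} In this step, modules are taken over the ring generated by $x_1,\ldots,x_s$. By Lemma \ref{lem:rigid}, every subquotient of $H_G$ is isomorphic to $H_{G'}$ for some $G'\subset G$. If $G_1$ and $G_2$ are disjoint, then $H_{G_1}$ and $H_{G_2}$ have no common nonzero subquotient. Indeed, the graph of an isomorphism $H_{G_1'}\to H_{G_2'}$, with $G_i'\subset G_i$, is a submodule $H_F\subset H_{G_1'}\oplus H_{G_2'}$ meeting both summands trivially. So $F$ is negligible.

We claim that if $G_1,\ldots,G_r$ are disjoint and each $H_{G_i}$ is a subquotient of a module $Y$, then
\begin{equation}\label{eq:JH}
\mu\sum_i|G_i|\leq\dim Y+o(N).
\end{equation}
We use induction on $r$. Choose $Y''\subset Y'\subset Y$ with $Y'/Y''\cong H_{G_r}$. For $i<r$, this filtration induces a three-step filtration of $H_{G_i}$. Its middle quotient is also a subquotient of $H_{G_r}$, hence zero. So $G_i=G_i'\sqcup G_i''$, where $H_{G_i'}$ is a subquotient of $Y''$ and $H_{G_i''}$ is a subquotient of $Y/Y'$. The induction hypothesis for $Y''$ and $Y/Y'$ proves \eqref{eq:JH}.

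Fix $\sigma$. For $X\subset\Sigma\setminus\{\sigma\}$, the module $(Z\cap W_{X\cup\{\sigma\}})/(Z\cap W_X)$ embeds in $W_{\{\sigma\}}$ and surjects onto $H_{F(X\cup\{\sigma\})\setminus F(X)}$. The set $\{u\mid\sigma\in L_u\}$ is a disjoint union of subsets of the sets $F(X\cup\{\sigma\})\setminus F(X)$, one for each $X$. By \eqref{eq:JH}, its size is at most $(\dim W_{\{\sigma\}}+o(N))/\mu$. Summing over $\sigma$ gives
\[
\sum_{u\in U}|L_u|\leq(M+o(1))\,|U| .
\]

The graph is regular, so at most a fraction $1/4+o(1)$ of the edges have an endpoint with $|L_u|>8M$. Label each vertex by a uniformly random element of its list, or arbitrarily if the list is empty. By \eqref{eq:lists}, the expected fraction of satisfied edges is at least $(3/4-o(1))/(64M^2)$. For large $\nu$ this contradicts $\val(\cG)<1/(128M^2)$.
\end{proof}

\section{Hardness of approximation}\label{sec:hardness}

\subsection{Amplifying the gap}

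Keep $M,\Sigma,\Delta$ fixed. Take $\cB$ and $\delta$ from Proposition \ref{prop:decode}, and choose $t$ with $(1+\delta/3)^t\geq M$. We use a variant of the lexicographic product, which amplifies gaps in index coding \cite{BKL11,BC19}.

Let $\cG$ be an instance with vertex set $U$, let $\mu\geq1$, and put $n=\mu|U|$. Define
\[
H_0=\bigoplus_{u\in U}\CC^\mu,\qquad H_l=H_{l-1}^3=\bigoplus_{u\in U}\CC^{3^l\mu}.
\]
For each \emph{level} $l\in\{1,\ldots,t\}$ and each $u\in U$, choose an $s$-tuple of square matrices of size $3^{l-1}\mu$. As in \S\ref{sec:models}, the tuples of level $l$ define an action of $\cF$ on $H_{l-1}$.

We define partial matrices $Q^{(l)}$ with $n\times n$ blocks. The row blocks of $Q^{(l)}$ are indexed by sequences of $l$ rows in $\cB^3$, and its column blocks by sequences of $l$ columns in $\cB^3$. An index is \emph{standard} if it consists of standard basis vectors. The standard indices correspond to the $3^l$ copies of $H_0$ in $H_l$. Let $Q^{(0)}$ be the $n\times n$ identity matrix. The block of $Q^{(l)}$ in position $((b,i),(a,j))$ is:
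\begin{enumerate}
\item[(Q1)] zero, if $ba=0$;
\item[(Q2)] the block $(i,j)$ of $Q^{(l-1)}$, if $ba=1$ and that block is known;
\item[(Q3)] the block $(i,j)$ of the operator $ba$ on $H_{l-1}$, if $ba\in\cF$ and $i,j$ are standard.
\end{enumerate}
All other blocks are missing. By induction, the standard blocks of $Q^{(l)}$ form the identity of $H_l$, so the three rules are consistent.

Put $Q(\cG)=Q^{(t)}$. Its pattern depends only on $M,\Sigma,\Delta$. Its known entries are integer polynomials of bounded degree in the entries of the tuples.

\begin{proposition}\label{prop:amplify}
The following statements hold:
\begin{enumerate}
\item[(i)] If $\val(\cG)=1$ and the tuples are rational, then $Q(\cG)$ has a rational completion of rank at most $3^tn$.
\item[(ii)] If $\val(\cG)<1/(128M^2)$ and the tuples of each level form a separated family, then $\mr(Q(\cG))\geq M\,3^tn$.
\end{enumerate}
\end{proposition}

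\begin{proof}
(i) A labeling satisfying all edges extends the action on each $H_{l-1}$ to $\cA$. Then a column $a$ defines a map $H_{l-1}\to H_l$, and a row $b$ defines a map $H_l\to H_{l-1}$. Starting from the identity of $H_0$, define maps $H_0\to H_l$ and $H_l\to H_0$ recursively by $\alpha_{(a,j)}=a\circ\alpha_j$ and $\beta_{(b,i)}=\beta_i\circ b$. For standard indices these are the coordinate inclusions and projections. We have $\beta_{(b,i)}\alpha_{(a,j)}=\beta_i(ba)\alpha_j$, so by induction these products satisfy (Q1)--(Q3). The resulting completion factors through $H_t$.

(ii) Let $r_l=\mr(Q^{(l)})$, so that $r_0=n$. A completion of $Q^{(l)}$ contains a block diagonal submatrix made of three completions of $Q^{(l-1)}$. Hence $r_l\geq3r_{l-1}$. If $r_{l-1}>M3^{l-1}n$ for some $l\leq t$, we are done.

Otherwise fix $l$, and factor an optimal completion of $Q^{(l)}$ through a space $S$ of dimension $r_l$. Its blocks are $\beta_{(b,i)}\alpha_{(a,j)}$, for some maps $\alpha_{(a,j)}\colon H_0\to S$ and $\beta_{(b,i)}\colon S\to H_0$. Put
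\[
\rho=r_{l-1}\leq M\dim H_{l-1},\qquad W(a)=\sum_j\im\alpha_{(a,j)},\qquad K(b)=\bigcap_i\ker\beta_{(b,i)} .
\]
The maps with standard $j$ combine into $\alpha_a\colon H_{l-1}\to W(a)$, and those with standard $i$ combine into $\beta_b\colon S\to H_{l-1}$. Rules (Q1) and (Q3) give (M1) and (M3). If $ba=1$, then by (Q2) the matrix $(\beta_{(b,i)}\alpha_{(a,j)})_{i,j}$ is a completion of $Q^{(l-1)}$. Its rank is the dimension of the image of $W(a)$ in $S/K(b)$, which gives (M2).

By Proposition \ref{prop:decode}, these data are not a $(\cB,\delta)$-model. Therefore $r_l>(3+\delta)r_{l-1}$ for every $l$, and $r_t\geq(3+\delta)^tn\geq M3^tn$.
\end{proof}

\subsection{Tensors and forms}

\begin{theorem}\label{thm:main}
Fix integers $d\geq 4$ and $M\geq 1$. There is a randomized polynomial-time algorithm that turns a Boolean formula into an integer tensor $T$ of order $d$ and an integer $k$ such that:
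\begin{enumerate}
\item[(i)] if the formula is satisfiable, then $\rk_{\QQ}(T)\leq k$;
\item[(ii)] otherwise, $\rk_{\CC}(T)>Mk$ with probability at least $1/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Adding one-dimensional factors does not change the rank, so let $d=4$. Put $M'=2M+3$. By Theorem \ref{thm:LC}, we may start from a $(\Sigma,\Delta)$-instance $\cG$ whose value is $1$ if the formula is satisfiable, and less than $1/(128M'^2)$ otherwise. Taking disjoint copies, we may assume that its vertex set $U$ is large.

Use the construction above with $M'$ in place of $M$, and with $\mu=|U|$, so that $n=|U|^2$. Let $q=n^{O(1)}$ be the number attached in \S\ref{sec:transfer} to the pattern of $Q(\cG)$ and to $n$. Let $Q_1,\ldots,Q_q$ be copies of $Q(\cG)$, each with its own tuples. Let $\theta$ be the list of the entries of all these tuples and of $\varphi$, and put
\[
T(\theta)=T(Q_1,\ldots,Q_q;\varphi),\qquad k=2\cdot3^tnq .
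\]
The algorithm outputs $k$ and $T(\theta)$, for a random integer vector $\theta$ specified below.

If $\val(\cG)=1$, then Proposition \ref{prop:amplify}(i) and Theorem \ref{thm:transfer}(i) give $\rk_\QQ T(\theta)\leq3^tnq+2q\leq k$ for every integer vector $\theta$.

Suppose that $\val(\cG)<1/(128M'^2)$. Let $\cG'$ be the disjoint union of $q$ copies of $\cG$. It has the same value, and $Q_1\oplus\cdots\oplus Q_q=Q(\cG')$, with the same $\mu$. Since $\cG'$ has $\mu^{O(1)}$ vertices, Theorem \ref{thm:pisier} provides a separated family for each level.

Being separated is an open condition on unitary tuples. A product of unitary groups is connected and Zariski dense in the corresponding space of matrices, so almost all of its points have algebraically independent entries. Hence there is a complex vector $\theta_0$, with entries algebraically independent over $\QQ$, for which all the families are separated. By Proposition \ref{prop:amplify}(ii) and Theorem \ref{thm:transfer}(ii),
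\[
\rk_\CC T(\theta_0)\geq M'3^tnq-3q>Mk .
\]

The set $\mathcal Z=\{\theta\mid\rk_\CC T(\theta)\leq Mk\}$ is constructible and defined over $\QQ$. It does not contain the generic point $\theta_0$, so it is not Zariski dense. It is a linear projection of a variety defined by equations of bounded degree in $n^{O(1)}$ variables. By the B\'ezout inequality \cite{Hei83}, its closure has degree at most $D_0=2^{n^{O(1)}}$, and so it lies in a hypersurface of degree at most $D_0$. Choose the entries of $\theta$ independently and uniformly from $\{1,\ldots,2D_0\}$. They have polynomially many bits, and by the Schwartz--Zippel lemma $\theta\notin\mathcal Z$ with probability at least $1/2$.
\end{proof}

The \emph{Waring rank} over $\KK$ of a form of degree $d$ is the least number of $d$-th powers of linear forms over $\KK$ of which it is a linear combination.

\begin{corollary}\label{cor:main}
Let $\KK$ be a field of characteristic zero and let $d\geq4$. Unless $\mathrm{NP}=\mathrm{ZPP}$, no polynomial-time algorithm approximates within a constant factor the rank over $\KK$ of integer tensors of order $d$, or the Waring rank over $\KK$ of integer forms of degree $d$.
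\end{corollary}

\begin{proof}
Every finitely generated subfield of $\KK$ embeds in $\CC$. Hence $\rk_\CC(T)\leq\rk_\KK(T)\leq\rk_\QQ(T)$ for an integer tensor $T$. By Theorem \ref{thm:main}, a constant-factor approximation of $\rk_\KK$ puts satisfiability in $\mathrm{coRP}$, which implies $\mathrm{NP}=\mathrm{ZPP}$.

Now view $T$ as a multilinear form of degree $d$ in $d$ disjoint sets of variables. A product of $d$ linear forms is a linear combination of $2^{d-1}$ powers, and the multilinear part of a power is a decomposable tensor. So the Waring rank of this form lies between $\rk_\KK(T)$ and $2^{d-1}\rk_\KK(T)$, and the second assertion follows from the first.
\end{proof}

\section{Outlook and open problems}\label{sec:outlook}

The fourth factor is needed in Lemma \ref{lem:relations}. The overlap of two parts is controlled through a third factor from which variables may be discarded. In order three, with one factor left untouched, there is no such factor for the remaining pair.

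\begin{question}
Is the rank of three-way tensors NP-hard to approximate within every constant factor, under randomized reductions?
\end{question}

Our factor is an arbitrary constant, but the degree of the reduction depends on it, through the compactness argument in Proposition \ref{prop:decode} and the number of missing blocks.

\begin{question}
Is there an $\varepsilon>0$ such that the rank of $n\times n\times n\times n$ tensors is NP-hard to approximate within $n^\varepsilon$?
\end{question}

Proposition \ref{prop:lift} differentiates an exact decomposition, and both it and Lemma \ref{lem:rigid} rely on Hermitian geometry.

\begin{question}
Does Theorem \ref{thm:main} hold for border rank? Does it hold over finite fields?
\end{question}

\begin{small}
\begin{thebibliography}{99}

\bibitem{AFT11} B.~Alexeev, M.~A.~Forbes and J.~Tsimerman, \emph{Tensor rank: some lower and upper bounds}, Proc. CCC 2011.

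\bibitem{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy, \emph{Proof verification and the hardness of approximation problems}, J. ACM \textbf{45} (1998).

\bibitem{Ati82} M.~F.~Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. \textbf{14} (1982).

\bibitem{BDWY11} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff, \emph{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proc. STOC 2011.

\bibitem{BIJL18} M.~Bl\"aser, C.~Ikenmeyer, G.~Jindal and V.~Lysikov, \emph{Generalized matrix completion and algebraic natural proofs}, Proc. STOC 2018.

\bibitem{BKL11} A.~Blasiak, R.~Kleinberg and E.~Lubetzky, \emph{Lexicographic products and the power of non-linear network coding}, Proc. FOCS 2011.

\bibitem{BC19} B.~Bukh and C.~Cox, \emph{On a fractional version of Haemers' bound}, IEEE Trans. Inform. Theory \textbf{65} (2019).

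\bibitem{BCS97} P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi, \emph{Algebraic Complexity Theory}, Springer, 1997.

\bibitem{Der22} H.~Derksen, \emph{The $G$-stable rank for tensors and the cap set problem}, Algebra Number Theory \textbf{16} (2022).

\bibitem{Fei98} U.~Feige, \emph{A threshold of $\ln n$ for approximating set cover}, J. ACM \textbf{45} (1998).

\bibitem{HMRW14} M.~Hardt, R.~Meka, P.~Raghavendra and B.~Weitz, \emph{Computational limits for matrix completion}, Proc. COLT 2014.

\bibitem{Has90} J.~H{\aa}stad, \emph{Tensor rank is NP-complete}, J. Algorithms \textbf{11} (1990).

\bibitem{Hei83} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983).

\bibitem{HL13} C.~J.~Hillar and L.-H.~Lim, \emph{Most tensor problems are NP-hard}, J. ACM \textbf{60} (2013).

\bibitem{KN79} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

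\bibitem{KY22} L.~K\"uhne and G.~Yashfe, \emph{On entropic and almost multilinear representability of matroids}, arXiv:2206.03465.

\bibitem{Lov26} B.~Lovitz, \emph{Explicit tensors beyond the linear flattening barrier}, arXiv:2610.08504.

\bibitem{LZ08} A.~Lubotzky and E.~Zelmanov, \emph{Dimension expanders}, J. Algebra \textbf{319} (2008).

\bibitem{Pee96} R.~Peeters, \emph{Orthogonal representations over finite fields and the chromatic number of graphs}, Combinatorica \textbf{16} (1996).

\bibitem{Pis14} G.~Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem{Raz98} R.~Raz, \emph{A parallel repetition theorem}, SIAM J. Comput. \textbf{27} (1998).

\bibitem{SS18} M.~Schaefer and D.~\v{S}tefankovi\v{c}, \emph{The complexity of tensor rank}, Theory Comput. Syst. \textbf{62} (2018).

\bibitem{Shi16} Y.~Shitov, \emph{How hard is the tensor rank?}, arXiv:1611.01559.

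\bibitem{SWZ19} Z.~Song, D.~P.~Woodruff and P.~Zhong, \emph{Relative error tensor low rank approximation}, Proc. SODA 2019.

\bibitem{Swe18} J.~Swernofsky, \emph{Tensor rank is hard to approximate}, Proc. APPROX/RANDOM 2018.

\end{thebibliography}
\end{small}

\end{document}
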